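\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\hl}{h_{\mathrm{line}}}
\DeclareMathOperator{\Leb}{Leb}

\title{On digit statistics in several bases and self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset\R$ be a self-similar set, and let $\cB$ be a set of pairwise multiplicatively independent integer bases, each independent of some contraction ratio of $K$. For each $b\in\cB$ let $\nu_b$ be a times-$b$ invariant measure. We prove that the points of $K$ that equidistribute for $\nu_b$ in every base $b\in\cB$ form a set of Hausdorff dimension at least $\dim K-\sum_b(1-h(\nu_b)/\log b)$. If the measures are ergodic and $K$ is homogeneous with the open set condition, the dimension equals the positive part of this number. We also prove Furstenberg's intersection bound for any number of bases, and show that for infinitely many $n$ the primes $3,5,7$ contribute only $n^{o(1)}$ to $\binom{2n}{n}$.
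\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}

Fix an integer $b\ge2$, and consider the map $T_b(x)=bx \bmod 1$ of $\T=\R/\mathbb Z$. Given a $T_b$-invariant probability measure $\nu$, a real number is \emph{$\nu$-generic in base $b$} if its $T_b$-orbit equidistributes for $\nu$. When $\nu$ has no atom at $0$, this says that each block of digits occurs with the frequency that $\nu$ assigns to it. For Lebesgue measure it is normality. Write
\[
\Delta(\nu)=1-\frac{h(\nu)}{\log b}\in[0,1],
\]
where $h(\nu)$ is the entropy of $\nu$ under $T_b$. It is classical that the $\nu$-generic numbers have Hausdorff dimension $1-\Delta(\nu)$; see Eggleston \cite{Egg} and Colebrook \cite{Col}.

We write $s\not\sim b$, and call $s,b$ \emph{multiplicatively independent}, if $\log|s|/\log b\notin\mathbb Q$. Expansions in independent bases are expected to be unrelated. So one should be able to prescribe the statistics of a number in several bases at once, and the codimensions $\Delta(\nu)$ should add up. The same should hold inside any fractal that does not resonate with the bases. In this paper we prove that this is so for self-similar sets.

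A \emph{self-similar IFS} is a finite family $\Phi=\{f_i(x)=s_ix+c_i\}$ with $0<|s_i|<1$, whose maps do not all have the same fixed point. Its \emph{attractor} is the non-empty compact set $K$ with $K=\bigcup_if_i(K)$. The IFS is \emph{homogeneous} if all the $s_i$ are equal. It satisfies the \emph{open set condition} if the $f_i$ map some non-empty open set onto pairwise disjoint subsets of itself. We write $\dim$ for Hausdorff dimension, with $\dim\emptyset=0$, and $\delta^+=\max\{\delta,0\}$.

\begin{theorem}\label{thm:main}
Let $K$ be the attractor of a self-similar IFS $\Phi=\{s_ix+c_i\}$. Let $\cB$ be a finite or infinite set of pairwise multiplicatively independent integers $b\geq 2$, and suppose that for every $b\in\cB$ there is $i$ with $s_i\not\sim b$. For each $b\in\cB$ let $\nu_b$ be a $T_b$-invariant probability measure and let $g_b\in\mathrm{diff}^1(\R)$. Put
\[
E=\{x\in K:\ g_b(x)\text{ is $\nu_b$-generic in base $b$ for all }b\in\cB\},\qquad
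\delta=\dim K-\sum_{b\in\cB}\Delta(\nu_b).
\]
\begin{enumerate}
\item If $\delta>0$, then $\dim E\ge\delta$.
\item If $\Phi$ is homogeneous and satisfies the open set condition, and every $\nu_b$ is ergodic, then $\dim E=\delta^+$.
\end{enumerate}
\end{theorem}

For example, the points of the middle-thirds Cantor set whose binary digits have the statistics of a coin with bias $p\in(0,1)$ form a set of dimension
\[
\Big(\frac{\log2}{\log3}-p\log_2p-(1-p)\log_2(1-p)-1\Big)^+ .
\]
Part (1) needs no separation condition. Its arithmetic hypothesis cannot be dropped, as the Cantor set with $b=3$ and Lebesgue measure shows. Homogeneity cannot be dropped from part (2): add the map $x/100+1/2$ to the IFS of the Cantor set, and take $b=3$ with the Cantor--Lebesgue measure. The case of an interval deserves its own statement.

\begin{corollary}\label{cor:interval}
Let $\cB$ be a set of pairwise multiplicatively independent bases, and let $\nu_b$ be $T_b$-invariant for $b\in\cB$. The set of numbers that are $\nu_b$-generic in base $b$ for all $b\in\cB$ has dimension at least $(1-\sum_b\Delta(\nu_b))^+$. Equality holds if the $\nu_b$ are ergodic.
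\end{corollary}

The proof also gives Furstenberg's intersection bound in any number of bases, and a version of Theorem \ref{thm:main} for integers.

\begin{theorem}\label{thm:intersect}
Let $b_1,\dots,b_k$ be pairwise multiplicatively independent bases, let $A_i\subset\T$ be closed and $T_{b_i}$-invariant, and let $g_i$ be invertible affine maps of $\R$. Then the set of $x\in[0,1]$ with $g_i(x)\bmod1\in A_i$ for all $i$ has upper box dimension at most $\big(1-\sum_i(1-\dim A_i)\big)^+$.
\end{theorem}

\begin{theorem}\label{thm:integers}
Let $b_1,\dots,b_k$ be pairwise multiplicatively independent bases, let $D_i\subset\{0,\dots,b_i-1\}$ have at least two elements, and put $\delta=1-\sum_i(1-\log|D_i|/\log b_i)$. Let $\mathcal N_\epsilon(X)$ count the integers $n\in[X,2X)$ such that, for each $i$, at most $\epsilon\log X$ of the base-$b_i$ digits of $n$ lie outside $D_i$.
\begin{enumerate}
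\item If $\delta>0$ and $\epsilon>0$, then $\mathcal N_\epsilon(X)\ge X^{\delta-\epsilon}$ for all large integers $X$.
\item For every $\eta>0$ there is $\epsilon>0$ such that $\mathcal N_\epsilon(X)\le X^{\delta^++\eta}$ for all large integers $X$.
\end{enumerate}
\end{theorem}

Graham asked whether $\binom{2n}{n}$ is coprime to $105$ for infinitely many $n$; see \cite{EGRS,Pom}. This is a question about digits in the bases $3,5,7$, for which $\delta=0.02595\ldots$.

\begin{corollary}\label{cor:graham}
Let $\epsilon>0$ and let $X$ be large. There are at least $X^{0.0259}$ integers $n\in[X,2X)$ for which the largest divisor of $\binom{2n}{n}$ composed of the primes $3,5,7$ is at most $n^\epsilon$. There are at most $X^{0.026}$ integers $n\le X$ for which $\binom{2n}n$ is coprime to $105$.
\end{corollary}

Our lower bounds allow a vanishing proportion of exceptional digits. So they do not answer Graham's question itself, and they give no lower bound for the sets in Theorem \ref{thm:intersect}. We also do not know whether ergodicity is needed in Theorem \ref{thm:main}(2).

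Theorem \ref{thm:main} joins two lines of work. The first began with Cassels \cite{Cas} and Schmidt \cite{Sch}, who found normal numbers in missing digit sets. Pollington \cite{Pol} showed that normality and non-normality can be prescribed in independent bases on a set of full dimension. Hochman and Shmerkin \cite{HS15} gave a geometric criterion for typical points of a measure to be normal. Using it, Algom, Baker and Shmerkin \cite{ABS} proved that if some $s_i\not\sim b$, then almost every point for a $C^1$ image of a self-similar measure is normal in base $b$; they allow $b$ to be any Pisot number. See \cite{Alg} for a survey, and \cite{CY} for recent quantitative results on missing digit measures. These theorems concern typical points, and correspond to the case $\Delta(\nu_b)=0$. Theorem \ref{thm:main}(1) has the same arithmetic hypothesis as \cite{ABS}, and describes which other statistics occur.

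The second line began with Furstenberg's intersection conjecture \cite{Fur70}, which is the case $k=2$ of Theorem \ref{thm:intersect}. It was proved by Shmerkin \cite{Shm} and by Wu \cite{Wu}, and Austin \cite{Aus} gave a third proof. For one base, the upper bound in Theorem \ref{thm:main}(2) is essentially a consequence of these works. For $k\ge3$, Theorem \ref{thm:intersect} was, to our knowledge, available only when the numbers $1/\log b_i$ are linearly independent over $\mathbb Q$. This is not known for $3,5,7$, and the exponent $0.026$ in Corollary \ref{cor:graham} was obtained by Burrell and Yu \cite{BY} under Schanuel's conjecture. Corso and Shmerkin \cite{CS} bounded the slices of $A_1\times\dots\times A_k$ by hyperplanes.

Much less was known about lower bounds. Marstrand-type theorems produce large intersections after a random scaling and translation, but say nothing about sets in a given position. Erd\H os, Graham, Ruzsa and Straus \cite{EGRS} constructed integers with small digits in two bases. For more bases, Croot, Mousavi and Schmidt \cite{CMS} and Bloom and Croot \cite{BC} constructed integers with most digits small, provided that the bases are sufficiently large. Theorem \ref{thm:integers} removes this proviso, and reaches both the threshold and the exponent predicted by Pomerance's heuristic \cite{Pom}.

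Our method has three steps. We view $x\mapsto(g_b(x))_b$, near a point of $K$, as a line in a torus. Zooming into a cylinder of $K$ produces a new line, with a new slope and a new position. The first step is an entropy inequality. It says that whenever the zooming involves some randomness, the position of the line has full dimension. The second step deduces an upper bound for the number of good points on any line.

The third step turns the upper bound into a lower bound. Since the upper bound matches the average over all positions, concentration of measure shows that all but an exponentially small set of positions have the expected number of good points. The line we are given may be one of the exceptions. We therefore zoom in at random, choosing among good cylinders whenever there are enough of them. By the first step, this process rarely visits the exceptional set, wherever it starts.

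Several ingredients are borrowed. The zooming dynamics, and the idea of recovering a slope from two points on a line, are Furstenberg's \cite{Fur70}. The use of the zero entropy of the slopes goes back to Wu \cite{Wu}, and for one base the first two steps are close to \cite{Aus}. Lemma \ref{lem:dims} is in the spirit of local entropy averages \cite{HS12} and of the Ledrappier--Young formula \cite{LY}. For several bases we use the osculating flag of a curve of directions, as in the restricted projection theorem of Gan, Guo and Wang \cite{GGW}, although we do not need that theorem. Steering relative positions under renormalization is an idea of Moreira and Yoccoz \cite{MY}, who perturb the sets at random. Our use of concentration is a form of the blowing-up lemma \cite{AGK}.

\subsection{Statement of the main steps in the proof}\label{sec:steps}

A \emph{configuration} consists of an IFS $\{\lambda x+a\}_{a\in\cD}$ with the open set condition, where $0<\lambda<1$ and $2\le|\cD|<\infty$, together with integer bases $b_1,\dots,b_k$ such that $1/\lambda,b_1,\dots,b_k$ are pairwise multiplicatively independent. Put $\ell=\log(1/\lambda)$. For a finite or infinite word $a=(a_0,a_1,\dots)$ over $\cD$, write
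\[
x(a)=\sum_na_n\lambda^n,\qquad a|_n=(a_0,\dots,a_{n-1}).
\]
We use two standard consequences of the open set condition: the attractor has dimension $\log|\cD|/\ell$, and $a\mapsto x(a)$ is finite-to-one on $\cD^{\mathbb N}$.

Let $\cT=\prod_i(1/b_i,1]$. A \emph{line} is a pair $(t,z)\in\cT\times\T^k$, thought of as the map $x\mapsto z+tx$. For $t\in\cT$ and $n\ge0$, let $n_i(t,n)\geq0$ be the integer for which
\[
(R^nt)_i:=b_i^{\,n_i(t,n)}\lambda^nt_i\in(1/b_i,1].
\]
In the coordinates $u_i=-\log t_i/\log b_i\in[0,1)$, the map $R$ is the rotation of $\T^k$ by $\theta=(\ell/\log b_i)_i$, and $n_i(t,n)=\lfloor u_i+n\theta_i\rfloor$. Each $\theta_i$ is irrational. With $\sigma$ the left shift, define
\[
\Omega=\cT\times\cD^{\mathbb N}\times\T^k,\qquad S(t,a,y)=\big(Rt,\ \sigma a,\ (b_i^{\,n_i(t,1)}y_i)_i\big).
\]
We regard $t,a,y$, as well as $x=x(a)$ and $z=y-tx\in\T^k$, as random variables on $\Omega$. Then
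\begin{equation}\label{eq:update}
z_i\circ S^n=b_i^{\,n_i(t,n)}\big(z_i+t_i\,x(a|_n)\big).
\end{equation}
So the line at time $n$ is determined by the line at time $0$ and by $a|_n$.

Let $W_n$ record the word $a|_n$, the integers $n_i(t,r)$ for $r\le n$, and the first $n_i(t,n)$ base-$b_i$ digits of each $y_i\in[0,1)$. Then $W_{r+n}$ carries the same information as $(W_r,W_n\circ S^r)$. Let $H$ denote Shannon entropy. For an $S$-invariant probability measure $\PP$, put
\[
h(\PP)=\lim_{n\to\infty}\frac1nH(W_n\mid t),\qquad \hl(\PP)=\lim_{n\to\infty}\frac1nH(a|_n\mid t,z).
\]
Both sequences of entropies are subadditive, the second by \eqref{eq:update}. So both limits exist and are infima. The first step is the following inequality, proved in Section \ref{sec:entropy}.

\begin{theorem}\label{thm:entropy}
Let $\PP$ be $S$-invariant, and suppose that the conditional law of $a$ given $(t,z)$ is almost surely non-atomic. Then $h(\PP)\ge k\ell+\hl(\PP)$.
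\end{theorem}

The other two steps are counting statements. Write $\cE_{b,n}(y)=\frac1n\sum_{j<n}\delta_{T_b^jy}$. For probability measures on $\T$ let $d(\nu,\nu')=\sup|\int\varphi\,d\nu-\int\varphi\,d\nu'|$, the supremum being over $1$-Lipschitz $\varphi$. Summing a geometric series shows that
\begin{equation}\label{eq:stable}
d\big(\cE_{b,n}(y),\cE_{b,n}(y+v)\big)=O(1/n)\quad\text{if $v=O(b^{-n})$, or if $v=qb^{-j}$ with $q,j\in\mathbb Z$, $|q|<b$.}
\end{equation}
Adding or removing $O(1)$ points of the orbit also has an effect of size $O(1/n)$.

For each $i$ let $\cM_i$ be a non-empty closed set of $T_{b_i}$-invariant probability measures. Put $N_i=\lfloor N\theta_i\rfloor$, and
\begin{gather*}
Z_N(t,z,\epsilon)=\#\Big\{a\in\cD^N:\ d\big(\cE_{b_i,N_i}(z_i+t_ix(a)),\cM_i\big)\le\epsilon\text{ for all }i\Big\},\\
\delta=\frac{\log|\cD|}{\ell}-\sum_{i=1}^k\inf_{\nu\in\cM_i}\Delta(\nu).
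\end{gather*}
We call $\cM_i$ a \emph{face} if it is convex, and contains two invariant measures whenever it contains a proper convex combination of them. A single ergodic measure is a face. So is the set of all invariant measures on a closed invariant set.

\begin{theorem}\label{thm:upper}
Suppose that each $\cM_i$ is a face. For every $\eta>0$ there is $\epsilon>0$ such that, for all large $N$, every line satisfies $Z_N(t,z,\epsilon)\le\lambda^{-(\delta^++\eta)N}$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Suppose that $\cM_i=\{\nu_i\}$ for invariant measures $\nu_i$, and that $\delta>0$. For every $\epsilon>0$ and all large $N$, every line satisfies $Z_N(t,z,\epsilon)\ge\lambda^{-(\delta-\epsilon)N}$.
\end{theorem}

These are proved in Sections \ref{sec:upper} and \ref{sec:lower}. In Section \ref{sec:main} we derive from them the results stated above.

We will take weak limits on $\Omega$ several times, using the following observation. Suppose that $S\PP_N-\PP_N\to0$ in total variation. Since $\theta_i$ is irrational, the law of each $u_i$ tends to Lebesgue measure. Hence no mass escapes to the boundary of $\cT$, and a subsequence of $\PP_N$ converges to a probability measure on $\Omega$. The discontinuities of $S$ and of $n_i(t,1)$ lie in finitely many sets $\{u_i=\text{const}\}$, which are null for the limit. So the limit is $S$-invariant. In particular, the invariant measures form a compact convex set.

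\section{Proof of Theorem \ref{thm:entropy}}\label{sec:entropy}

Throughout this section $\PP$ is as in Theorem \ref{thm:entropy}, and $I$ denotes mutual information. We often use that $H(A\mid B)=O(1)$ when $B$ determines $A$ up to boundedly many possibilities. For a vector $v$, let $[v]_n$ be the dyadic cube of side $2^{-\lfloor n\ell/\log2\rfloor}\asymp\lambda^n$ containing $v$.

\subsection{A flag of projections}

We first check that the digits carry little information about the slope.

\begin{lemma}\label{lem:zero}
$H(W_n)=H(W_n\mid t)+o(n)$.
\end{lemma}

\begin{proof}
For a finite partition $\mathcal P$ of $\cT$ and $q,m\geq 1$, invariance gives
\[
H(W_{qm})\le H\Big(\bigvee_{r<qm}R^{-r}\mathcal P\Big)+qH(W_m\mid\mathcal P).
\]
The first term is $o(q)$, since rotations have zero entropy. So $\lim H(W_n)/n\le H(W_m\mid\mathcal P)/m$. Refining $\mathcal P$ and then letting $m\to\infty$ gives $\lim H(W_n)/n\le h(\PP)$. The reverse inequality is trivial.
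\end{proof}

The law of $u$ is invariant under the closed subgroup of $\T^k$ generated by $\theta$. Its Lie algebra $\mathfrak g$ is a rational subspace of $\R^k$. Since $\theta_i$ is irrational, $\mathfrak g$ contains a rational vector $\xi$ with $\xi_i\ne0$. For such a vector $\xi_i\log b_i\ne\xi_j\log b_j$ for all $j\neq i$, because $b_i\not\sim b_j$. Thus the linear forms $0,\xi_1\log b_1,\dots,\xi_k\log b_k$ are pairwise distinct on $\mathfrak g$. Fix $\xi\in\mathfrak g$ for which the numbers
\[
\kappa_0=0,\qquad\kappa_i=\xi_i\log b_i\quad(1\le i\le k)
\]
are distinct.

Represent $y_i$ in $[0,1)$, and define the bounded random variables
\[
w=(w_0,\dots,w_k)=\Big(x,\frac{y_1}{t_1},\dots,\frac{y_k}{t_k}\Big),\qquad
L_j=\sum_{i=0}^k\frac{\kappa_i^{\,j}\,w_i}{\prod_{i'\ne i}(\kappa_i-\kappa_{i'})}\quad(0\le j\le k),
\]
with $0^0=1$. By Vandermonde's determinant, the $L_j$ are linearly independent forms in $w$. By Lagrange interpolation, at $w=(1,\dots,1)$ we have $L_0=\dots=L_{k-1}=0$ and $L_k=1$. Put $V_j=(L_0,\dots,L_{j-1})$ for $0\le j\le k$, so that $V_0$ is trivial.

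Given $t$, knowing $V_k$ is the same as knowing $(y_i-t_ix)_i\in\R^k$, which is a bounded lift of $z$. Therefore
\begin{equation}\label{eq:lift}
\text{$(t,V_k)$ is equivalent to $(t,z)$ together with a finite-valued variable.}
\end{equation}
Also, $L_k-x$ is a function of $V_k$. Finally, the definition of $R$ shows that
\begin{equation}\label{eq:scale}
w-\lambda^r\,w\circ S^r\ \text{ is a function of }(t,W_r).
\end{equation}

\begin{lemma}\label{lem:dims}
There are numbers $e_0=0,e_1,\dots,e_k$ with $H([V_j]_n\mid t)=e_jn\ell+o(n)$. Moreover, if $j<k$ and $\gamma_j=e_{j+1}-e_j$, then uniformly for $0\le r\le n$,
\begin{equation}\label{eq:LY}
H([V_j]_n,[L_j]_r\mid t)=(e_jn+\gamma_jr)\ell+o(n).
\end{equation}
\end{lemma}

\begin{proof}
Fix $j$ and put $A_r(n)=H([V_j\circ S^r]_n\mid t,W_r)$. By invariance, $A_r(n)$ decreases in $r$ to a limit $A_\infty(n)=O(n)$. The chain rule and \eqref{eq:scale} give
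\[
A_r(n+n')\ge A_r(n)+A_{r+n}(n')-O(1).
\]
So $A_\infty$ is superadditive up to a constant, and $A_\infty(n)=e_jn\ell+o(n)$ for some $e_j$.

The increments $H(W_{r+1}\mid t)-H(W_r\mid t)$ decrease to $h(\PP)$. Hence
\[
0\leq A_0(n)-A_r(n)\le I(W_n\circ S^r;W_r\mid t)+O(1)\le H(W_n\mid t)-nh(\PP)+O(1)=o(n).
\]
Thus $A_r(n)=e_jn\ell+o(n)$ uniformly in $r$. Taking $r=0$ proves the first assertion.

The left side of \eqref{eq:LY} equals $H([V_{j+1}]_r\mid t)+H([V_j]_n\mid t,[V_{j+1}]_r)$. The first term is $e_{j+1}r\ell+o(n)$. The second is at most $H([V_j]_n\mid t,[V_j]_r)=A_0(n)-A_0(r)$. By \eqref{eq:scale} it is at least $H([V_j]_n\mid t,W_r)-O(1)=A_r(n-r)-O(1)$. Both bounds equal $e_j(n-r)\ell+o(n)$.
\end{proof}

\subsection{Two points determine the slope}

We show by downward induction that $\gamma_j\ge1$ for all $j<k$. Fix $j<k$, and assume that either $j=k-1$ or $\gamma_{j+1}\ge1$. Fix $\epsilon\in(0,1)$, let $n$ be large, and put
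\[
U=[V_{j+1}]_{2n},\qquad G=([V_j]_{2n},[L_j]_n),\qquad W=W_{2n}.
\]
By \eqref{eq:LY},
\begin{equation}\label{eq:UG}
H(U\mid t)-H(G\mid t)=\gamma_jn\ell+o(n).
\end{equation}
Sample two points of $\Omega$, each with law $\PP$, that have the same value of $(t,U)$ and are conditionally independent given this value. Variables evaluated at the second point carry a prime.

\begin{claim}\label{claim:apart}
With probability $1-o(1)$ we have $|L_{j+1}-L'_{j+1}|>\lambda^{\epsilon n}$.
\end{claim}

\begin{proof}
Suppose first that $j=k-1$. The map $a\mapsto x$ is finite-to-one. So the hypothesis of the theorem and \eqref{eq:lift} show that the conditional law of $x$ given $(t,V_k)$ is almost surely non-atomic. The same then holds for $L_k$. By martingale convergence, the conditional law of $L_k$ given $(t,U)$ converges weakly to this non-atomic law, almost surely. The claim follows by bounded convergence.

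Now suppose that $\gamma_{j+1}\ge1$, and let $r=\lfloor\epsilon n\rfloor$. By \eqref{eq:LY} with $j+1$ in place of $j$,
\[
H([L_{j+1}]_r\mid t,U)\ge r\ell-o(n).
\]
The variable $[L_{j+1}]_r$ takes $O(\lambda^{-r})$ values. A distribution on these values with largest atom $p$ has entropy at most $(1-p)r\ell+O(1)$. So the largest conditional atom has expectation $o(1)$, which implies the claim.
\end{proof}

Let $\tau$ be uniform on $[0,\lambda^n]$ and independent of both points. Let $t^*\in\cT$ have coordinates $u-\tau\xi\bmod 1$. Since $\xi\in\mathfrak g$, the variables $t^*$ and $\tau$ are independent. The pair $(t^*,\tau)$ is equivalent to $(t,\tau)$.

Unless $t^*$ is within $O(\lambda^n)$ of the boundary of $\cT$, we have $t_i=e^{-\kappa_i\tau}t^*_i$. The exceptional event depends only on $t^*$ and has probability $O(\lambda^n)$. All the discrete variables below take $e^{O(n)}$ values, so this event contributes $o(1)$ to their entropies, and we ignore it.

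Define $w^*,L^*_i,G^*$ in the same way as $w,L_i,G$, with $t^*$ in place of $t$ and with the same $x$ and $y$. Then $w_i=e^{\kappa_i\tau}w_i^*$. So $L_i=L_i^*+O(\lambda^n)$ for all $i$, and by Taylor's formula
\begin{equation}\label{eq:taylor}
L_i=L_i^*+\tau L^*_{i+1}+O(\lambda^{2n}),\qquad L_i^*=L_i-\tau L_{i+1}+O(\lambda^{2n})\qquad(i<k).
\end{equation}
Note that $(t^*,W)$ determines $w^*$ up to $O(\lambda^{2n})$. We now bound $I(\tau;W,W'\mid t^*)$ from both sides.

\begin{claim}\label{claim:below}
$I(\tau;W,W'\mid t^*)\ge(1-\epsilon)n\ell-o(n)$.
\end{claim}

\begin{proof}
Since $U=U'$, we have $L_j-L_j'=O(\lambda^{2n})$. So \eqref{eq:taylor} gives
\[
(L_j^*-L_j^{*\prime})+\tau\,(L_{j+1}^*-L_{j+1}^{*\prime})=O(\lambda^{2n}).
\]
Both brackets are determined by $(t^*,W,W')$ up to $O(\lambda^{2n})$. By Claim \ref{claim:apart}, the second has modulus at least $\lambda^{\epsilon n}/2$ with probability $1-o(1)$. In that case $(t^*,W,W')$ determines $\tau$ up to $O(\lambda^{(2-\epsilon)n})$.

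Cut $[0,\lambda^n]$ into $\lceil\lambda^{-(1-\epsilon)n}\rceil$ equal intervals, and let $\hat\tau$ be the one containing $\tau$. We have shown that $H(\hat\tau\mid t^*,W,W')=o(n)$. On the other hand $H(\hat\tau\mid t^*)\ge(1-\epsilon)n\ell$, by independence.
\end{proof}

\begin{claim}\label{claim:above}
$I(\tau;W,W'\mid t^*)\le\gamma_jn\ell+o(n)$.
\end{claim}

\begin{proof}
From $U=U'$ and the second formula in \eqref{eq:taylor}, we get $L_i^*-L_i^{*\prime}=O(\lambda^{2n})$ for $i<j$, and $L_j^*-L_j^{*\prime}=O(\lambda^n)$. So $G^{*\prime}$ is determined up to boundedly many possibilities by $(t^*,W)$, and also by $(t^*,W')$. Therefore
\[
H(W,W'\mid t^*)\le2H(W\mid t^*)-H(G^*\mid t^*)+O(1).
\]
By the first formula in \eqref{eq:taylor}, $(G^*,\tau)$ determines $G$ up to boundedly many possibilities. Hence $H(G^*\mid t^*)\ge H(G^*\mid t^*,\tau)\ge H(G\mid t)-O(1)$, and so
\[
H(W,W'\mid t^*)\le2H(W)-H(G\mid t)+O(1).
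\]
In the other direction, conditional independence gives
\[
H(W,W'\mid t^*,\tau)=H(W,W'\mid t)\ge H(W\mid t)+H(W'\mid t,U)\ge2H(W\mid t)-H(U\mid t).
\]
Subtract the last two displays, and apply Lemma \ref{lem:zero} and \eqref{eq:UG}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Since $\epsilon$ was arbitrary, Claims \ref{claim:below} and \ref{claim:above} give $\gamma_j\ge1$. This completes the induction, and so $e_k\ge k$. By \eqref{eq:scale} and \eqref{eq:lift},
\[
H(W_n\mid t)\ge H([V_k]_n\mid t)+H(a|_n\mid t,V_k)-O(1)\ge kn\ell+H(a|_n\mid t,z)-o(n).
\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

To a probability measure $\PP$ on $\Omega$ we attach the measures
\[
\nu_i^\PP=\frac1{\theta_i}\int\sum_{j<n_i(t,1)}\delta_{T_{b_i}^jy_i}\,d\PP\qquad(1\le i\le k).
\]
On invariant measures, the map $\PP\mapsto\nu_i^\PP$ is affine and continuous.

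\begin{lemma}\label{lem:marginals}
If $\PP$ is invariant, then $\nu_i^\PP$ is a $T_{b_i}$-invariant probability measure, and
\[
h(\PP)\le\log|\cD|+\ell\sum_i\big(1-\Delta(\nu_i^\PP)\big).
\]
\end{lemma}

\begin{proof}
By invariance, $\int\sum_{j<n_i(t,n)}\delta_{T_{b_i}^jy_i}\,d\PP=n\theta_i\nu_i^\PP$. Since $n_i(t,n)=n\theta_i+O(1)$, the measures $\int\cE_{b_i,q}(y_i)\,d\PP$ converge to $\nu_i^\PP$ in total variation as $q\to\infty$. This proves the first assertion.

Cut the first $q$ digits of $y_i$ into blocks of length $m$, and average over the $m$ possible offsets. By subadditivity and concavity, the entropy of these $q$ digits is at most $(q/m)H_m+O(m)$, where $H_m$ is the entropy of the first $m$ digits under $\int\cE_{b_i,q}(y_i)\,d\PP$. Letting $q$ and then $m$ tend to infinity, we see that it is at most $q\,h(\nu_i^\PP)+o(q)$. Hence $h(\PP)\le\log|\cD|+\sum_i\theta_ih(\nu_i^\PP)$, which is the stated bound.
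\end{proof}

\begin{lemma}\label{lem:atoms}
If $\PP$ is ergodic and $\hl(\PP)>0$, then the conditional law of $a$ given $(t,z)$ is almost surely non-atomic.
\end{lemma}

\begin{proof}
Consider the event that $a$ is an atom of its own conditional law. Up to null sets, such an event is unchanged when a finite-valued variable is added to the conditioning. By \eqref{eq:update}, the triple $(t,z,a_0)$ arises in this way both from $(t,z)$ and from $(t,z)\circ S$. So the event is invariant, and has probability $0$ or $1$. In the second case the conditional laws are purely atomic. Under a purely atomic law $a|_n$ has entropy $o(n)$, so bounded convergence would give $\hl(\PP)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Suppose that the theorem fails. Then there are $s>\delta^+$ and, along a sequence of $N$, numbers $\epsilon_N\to0$ and lines $(t^N,z^N)$ with $Z_N(t^N,z^N,\epsilon_N)\ge\lambda^{-sN}$. Choose uniformly one of the words counted here, and extend it by a fixed tail to a random $\alpha\in\cD^{\mathbb N}$. Let $\PP_N$ be the law of
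\[
S^r\big(t^N,\alpha,z^N+t^Nx(\alpha)\big),
\]
where $r$ is uniform in $\{0,\dots,N-1\}$ and independent of $\alpha$. Pass to an invariant limit $\PP$.

Up to an error $O(1/N)$, the measure $\nu_i^{\PP_N}$ is an average of measures within $\epsilon_N$ of the convex set $\cM_i$. So $\PP$ belongs to
\[
\mathcal C=\{\PP'\text{ invariant}:\ \nu_i^{\PP'}\in\cM_i\text{ for all }i\}.
\]
By \eqref{eq:update}, for fixed $m$,
\[
H_{\PP_N}(a|_m\mid t,z)\ge\frac1N\sum_{r<N}\big(H(\alpha|_{r+m})-H(\alpha|_r)\big)\ge ms\ell-O(m^2/N).
\]
The quantity $H(a|_m\mid t,z)$ is the infimum of the expectations of $-\log q(a|_m\mid t,z)$ over continuous positive probability kernels $q$. So it is upper semicontinuous in the measure. It follows that $\hl(\PP)\ge s\ell$, and also that $\hl$ is upper semicontinuous. Moreover $\hl$ is convex, since the conditional entropy for a mixture of two measures exceeds the corresponding average by at most $\log2$.

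An upper semicontinuous convex function on a compact convex set attains its maximum at an extreme point (Bauer's principle). As the $\cM_i$ are faces, the extreme points of $\mathcal C$ are ergodic. So there is an ergodic $\PP'\in\mathcal C$ with $\hl(\PP')\ge s\ell>0$. By Lemma \ref{lem:atoms}, Theorem \ref{thm:entropy} and Lemma \ref{lem:marginals},
\[
k\ell+s\ell\le h(\PP')\le k\ell+\delta\ell .
\]
This contradicts $s>\delta^+$.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

We may assume that the $\nu_i$ are ergodic. Indeed, concatenate independent blocks of $q$ digits, each distributed as the first $q$ digits under $\nu_i$, and average the resulting measure over $q$ shifts. This gives ergodic measures of entropy at least $h(\nu_i)$ that converge to $\nu_i$ as $q\to\infty$.

Fix $0<\epsilon<\delta$. For a large integer $m$, put
\[
m_i=\lfloor m\theta_i\rfloor,\qquad M=\lceil\lambda^{-(\delta-\epsilon)m}\rceil\geq2 .
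\]
Define the \emph{cost} of a word $a\in\cD^m$ on the line $(t,z)$ to be
\[
\max_i\,d\big(\cE_{b_i,m_i}(z_i+t_ix(a)),\nu_i\big).
\]
Let $F_t(z)$ be the $M$-th smallest of these $|\cD|^m$ costs, counted with multiplicity. In this section, implied constants do not depend on $m$.

\subsection{Most lines}

\begin{lemma}\label{lem:most}
There is $c>0$ such that, for all large $m$ and all $t\in\cT$,
\[
\Leb\{z\in\T^k:\ F_t(z)>\epsilon/2\}\le e^{-cm}.
\]
\end{lemma}

\begin{proof}
By the ergodic theorem, the Shannon--McMillan--Breiman theorem and \eqref{eq:stable}, there are $\epsilon_m\to0$ such that
\[
B_i=\{y:\ d(\cE_{b_i,m_i}(y),\nu_i)\le\epsilon_m\}
\]
contains $e^{m_ih(\nu_i)-o(m)}$ of the $b_i$-adic intervals of length $b_i^{-m_i}$. Consequently
\[
\int Z_m(t,z,\epsilon_m)\,dz=|\cD|^m\prod_i\Leb(B_i)\ge\lambda^{-\delta m}e^{-o(m)}.
\]
For large $m$ this exceeds $2M$. By Theorem \ref{thm:upper}, the integrand is everywhere at most $\lambda^{-\delta m}e^{o(m)}$. So it is at least $M$ on a set of measure $e^{-o(m)}$. That is, uniformly in $t$,
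\begin{equation}\label{eq:notsmall}
\Leb\{z:\ F_t(z)\le\epsilon_m\}\ge e^{-o(m)}.
\end{equation}

A uniform $z\in\T^k$ is a function of $O(m)$ independent variables: the first $m_i$ base-$b_i$ digits of each $z_i$, and the $k$ remaining tails. By \eqref{eq:stable}, changing one variable changes every cost by $O(1/m)$, and so changes $F_t$ by $O(1/m)$. McDiarmid's inequality \cite{McD} states that a function of independent variables, which changes by at most $c_j$ with the $j$-th variable, deviates from its mean by $\eta$ or more with probability at most $2\exp(-2\eta^2/\sum_jc_j^2)$. Thus, for some $c_0>0$ and all $\eta>0$,
\[
\Leb\Big\{z:\ \Big|F_t(z)-\int F_t\Big|\ge\eta\Big\}\le2e^{-c_0\eta^2m}.
\]
Together with \eqref{eq:notsmall}, this forces $\int F_t\to0$ uniformly in $t$. Now take $\eta=\epsilon/4$.
\end{proof}

\subsection{Every line}

Partition $\cT$ and $\T^k$ into grids of $\lceil\lambda^{-m}\rceil^k$ congruent cells each. A \emph{box} is the product of a $t$-cell and a $z$-cell. By \eqref{eq:stable}, the cost of a word varies by $O(1/m)$ over a box. In each box fix one line, and fix $M$ words of least cost on that line. We call these words the \emph{menu} of the box.

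A box is \emph{bad} if $F_t(z)>\epsilon$ at its fixed line, and \emph{good} otherwise. For large $m$ we have the following, the second by Lemma \ref{lem:most}.
\begin{itemize}
\item[(a)] On a line in a good box, each word of the menu has cost at most $2\epsilon$.
\item[(b)] Over each $t$-cell, the proportion of bad boxes is at most $e^{-cm}$.
\end{itemize}

Starting from any line, we run the following walk. Choose a word uniformly from the menu of the current box. Use it to pass to the next line, by \eqref{eq:update} with $n=m$ and by replacing $t$ with $R^mt$. Then repeat.

\begin{claim}\label{claim:steer}
Fix a sufficiently large $m$. For all large $n$ and every initial line, the expected number of bad boxes among the first $n$ visited is at most $\epsilon n$.
\end{claim}

\begin{proof}
We work with the configuration given by the $m$-th iterate of the IFS. Its ratio is $\lambda^m$, its letters are the words in $\cD^m$, and its map is $S^m$. In this proof $a_0$, $a|_q$, $W_1$, $h$ and $\hl$ refer to that configuration.

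Suppose that the claim fails along a sequence of $n$, with initial lines $(t^n,z^n)$. Let $\alpha$ be the infinite sequence of words chosen by the walk. Let $\PP_n$ be the law of $S^{mr}(t^n,\alpha,z^n+t^nx(\alpha))$, with $r$ independent and uniform in $\{0,\dots,n-1\}$. Pass to an $S^m$-invariant limit $\PP$.

Given the past of the walk, any sequence $v$ of $q$ further words has probability at most $M^{-q}$. Hence for continuous $\varphi\ge0$,
\[
\int\varphi(t,z)\,\mathbf 1_{\{a|_q=v\}}\,d\PP_n\le M^{-q}\int\varphi(t,z)\,d\PP_n .
\]
This passes to the limit, so $\PP(a|_q=v\mid t,z)\le M^{-q}$ almost surely. Therefore the conditional laws of $a$ are non-atomic, and $\hl(\PP)\ge\log M$. Theorem \ref{thm:entropy} gives
\begin{equation}\label{eq:big}
H(W_1\mid t)\ge h(\PP)\ge km\ell+\log M .
\end{equation}

We now bound $H(W_1\mid t)$ from above. Call two boxes \emph{neighbours} if their closures meet. Each box has at most $9^k$ neighbours, itself included. Since $\PP(C)\geq\limsup\PP_n(C)$ for closed sets $C$, the letter $a_0$ almost surely lies in the menu of a neighbour of the box of $(t,z)$. For the same reason, with probability at least $\epsilon$ the box of $(t,z)$ is a neighbour of a bad box. Let $Q$ be the cell containing $z$. Using (b), we obtain
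\[
H(Q\mid t)\le km\ell-\epsilon cm+O(1),\qquad H(a_0\mid t,Q)\le\log M+O(1).
\]
Finally, $(t,Q,a_0)$ determines $y=z+tx$ up to $O(\lambda^m)$, so $H(W_1\mid t,Q,a_0)=O(1)$. Adding these three bounds contradicts \eqref{eq:big} when $m$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $N$ be large, put $n=\lfloor N/m\rfloor$, and fix a line $(t,z)$. The walk has $M^n$ equally likely paths of length $n$. By Claim \ref{claim:steer} and Markov's inequality, at least half of them have at most $2\epsilon n$ bad steps. Extend each such path arbitrarily to a word $a\in\cD^N$.

Cut the $T_{b_i}$-orbit of $z_i+t_ix(a)$ at the times $n_i(t,rm)$, $0\le r\le n$. The $r$-th piece has length $m_i+O(1)$. By \eqref{eq:update}, it starts within $O(\lambda^m)$ of $z_i'+t_i'x(a')$, where $(t',z')$ is the $r$-th line of the walk and $a'$ is the word chosen there. By (a) and \eqref{eq:stable}, at a good step the empirical measure of this piece is within $2\epsilon+O(1/m)$ of $\nu_i$. Since $d\le1/2$, we conclude that
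\[
d\big(\cE_{b_i,N_i}(z_i+t_ix(a)),\nu_i\big)\le3\epsilon+O(1/m)+O(m/N)\le4\epsilon
\]
when $m$ and then $N$ are large. So $Z_N(t,z,4\epsilon)\ge M^n/2\ge\lambda^{-(\delta-4\epsilon)N}$. As $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and the related results}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:main}}

After a translation we may assume that $0\in K$. Let $J$ be the convex hull of $K$. We may also assume that $g_b'>0$, since otherwise we can replace $g_b$ by $-g_b$ and reflect $\nu_b$.

Let $f$ be a composition of maps of $\Phi$ with a small ratio $r>0$. Let $n_b(f)$ be the integer for which
\[
t_b(f):=b^{n_b(f)}\,r\,g_b'(f(0))\in(1/b,1],\qquad\text{and put}\quad z_b(f)=b^{n_b(f)}g_b(f(0)).
\]
For any finite set of bases, these numbers define the \emph{line of $f$}. We have $n_b(f)=\log_b(1/r)+O_b(1)$. Since $g_b'$ is uniformly continuous on $J$,
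\[
b^{n_b(f)}g_b(f(x))=z_b(f)+t_b(f)x+o(1)\qquad\text{as $r\to0$, uniformly in $f$ and in $x\in J$}.
\]
Now let $\psi$ be another composition, with ratio $\rho>0$, and let $q=\lfloor\log_b(1/\rho)\rfloor\geq 1$. If $r$ is small enough in terms of $\rho$ and $g_b$, then \eqref{eq:stable} gives
\begin{equation}\label{eq:linearize}
d\Big(\cE_{b,q}\big(T_b^{\,n_b(f)}g_b(x)\big),\ \cE_{b,q}\big(z_b(f)+t_b(f)\psi(0)\big)\Big)=O(1/q)\qquad\text{for all }x\in f\psi(J).
\end{equation}
The implied constant depends only on $J$.

The next lemma is a variant of one due to Peres and Shmerkin \cite{PS}.

\begin{lemma}\label{lem:sub}
Let $b_1,\dots,b_k\in\cB$ and $\epsilon>0$. There is a family of at least $\lambda^{-(\dim K-\epsilon)}$ compositions of maps of $\Phi$, with a common ratio $\lambda\in(0,1)$ and pairwise disjoint images of $J$, such that $\lambda\not\sim b_i$ for all $i\le k$.
\end{lemma}

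\begin{proof}
For each $i$, the integer vectors $(q_j)$ with $\sum_jq_j\log|s_j|\in\mathbb Q\log b_i$ lie in a proper subspace, by the hypothesis on $\Phi$. Some vector with positive even entries avoids all these subspaces. So there is a composition $\phi$ with ratio $s>0$ such that $s\not\sim b_i$ for all $i$.

For small $r$, the set $K$ is covered by the images of $J$ under the compositions whose ratio has modulus in $(r\min_j|s_j|,r]$. Among these we can find $r^{-\dim K+\epsilon/2}$ pairwise disjoint images. Their ratios take only $(\log(1/r))^{O(1)}$ values, and we keep those with the most common value. If this value is negative, we compose them all on the right with an orientation-reversing map of $\Phi$. Finally, we compose them all on the right with $\phi^q$, where $0\le q\le k$. For each $i$, at most one $q$ gives a ratio that is not independent of $b_i$, so some $q$ works for all $i$. The final ratio is comparable to $r$, and the lemma follows for small $r$.
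\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Enumerate $\cB$, and let $\epsilon_j=\delta/(j+2)$ for $j\geq1$. Apply Lemma \ref{lem:sub} with $\epsilon_j$ to the first $j$ bases, or to all of them if there are fewer. Apply Theorem \ref{thm:lower} to the resulting configuration, with error $\epsilon_j$ and a large $N$. We obtain a ratio $\rho_j<1/j$ and a family of compositions with ratio $\rho_j$ and disjoint images of $J$, with the following property. For every line $(t,z)$, there are $M_j=\lceil\rho_j^{-(\delta-2\epsilon_j)}\rceil$ maps $\psi$ in the family such that, for each of these bases $b$,
\begin{equation}\label{eq:children}
d\big(\cE_{b,q}(z_b+t_b\psi(0)),\nu_b\big)\le\epsilon_j,\qquad q=\lfloor\log_b(1/\rho_j)\rfloor .
\end{equation}

We build a tree of compositions. Its root is one composition with a very small positive ratio. In a \emph{step of type $j$}, each current composition $f$ is replaced by $M_j$ compositions $f\psi$, where $\psi$ satisfies \eqref{eq:children} for the line of $f$. We make many steps of type $1$, then many of type $2$, and so on. All compositions at level $n$ have the same ratio $r_n$. We make so many steps of each type that \eqref{eq:linearize} applies at every step to the bases involved, and that $\log r_{n+1}/\log r_n\to1$.

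Let $E'\subset K$ be the set of points that lie in an interval $f(J)$ of every level. Fix $x\in E'$ and $b\in\cB$, and cut the orbit of $g_b(x)$ at the times $n_b(f)$ along the branch of $x$. A step of type $j$ contributes a piece of length $\log_b(1/\rho_j)+O_b(1)$. By \eqref{eq:linearize} and \eqref{eq:children}, the empirical measures of these pieces converge to $\nu_b$. The length of a piece is negligible compared with its starting time. So $g_b(x)$ is $\nu_b$-generic, and $E'\subset E$.

The intervals of level $n$ are disjoint and have length $r_n|J|$. The uniform measure on the tree gives each of them mass at most $r_n^{\delta-o(1)}$. An interval of length $r\in(r_{n+1},r_n]$ meets $O(1)$ of them, and so has mass at most $r^{\delta-o(1)}$. By the mass distribution principle, $\dim E'\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
It remains to show that $\dim E\le\delta^+$, and it suffices to do so for a finite set $\cB=\{b_1,\dots,b_k\}$. Replacing $\Phi$ by its second iterate, we have a configuration. Take $\cM_i=\{\nu_{b_i}\}$ and fix $\eta>0$. Let $\epsilon<1$ be given by Theorem \ref{thm:upper}, and let $N$ be large.

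Cut a coding of $x\in E$ into blocks of length $N$. Call a block \emph{atypical} if it is not counted by $Z_N(t,z,\epsilon)$, where $(t,z)$ is the line of the composition $f$ given by the earlier blocks. Consider the closed sets
\[
C_i=\{y:\ d(\cE_{b_i,N_i}(y),\nu_{b_i})\ge\epsilon/2\}.
\]
By ergodicity, $\nu_{b_i}(C_i)\to0$ as $N\to\infty$. If a late block is atypical, then by \eqref{eq:linearize} there is $i$ such that the orbit of $g_{b_i}(x)$ lies in $C_i$ at all times from $n_{b_i}(f)$ to $n_{b_i}(f)+\epsilon N_i/4$. These ranges are disjoint for different blocks. Since $g_{b_i}(x)$ is generic, the atypical blocks have upper density $O(\epsilon^{-1}\sum_i\nu_{b_i}(C_i))$. This is less than $\eta$ for large $N$.

So, for all large $q$, at most $\eta q$ of the first $q$ blocks of $x$ are atypical. By Theorem \ref{thm:upper}, there are at most $O(2^q\lambda^{-(\delta^++\eta)Nq}|\cD|^{\eta Nq})$ words of length $Nq$ with this property. As $|\cD|\le1/\lambda$, it follows that $\dim E\le\delta^++2\eta+\log2/(N\ell)$. Let $N\to\infty$ and then $\eta\to0$.
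\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:interval}]
For the lower bound, view $[0,1]$ as the attractor of an IFS with ratios $1/2,1/3,1/6$. For the upper bound we may assume that $\cB$ is finite. Then use the IFS $\{(x+j)/p\}_{0\le j<p}$, where $p$ is a prime dividing none of the bases.
\end{proof}

\subsection{Intersections and integers}

In this subsection we use the configuration $\{(x+j)/p\}_{0\le j<p}$, where $p$ is a prime dividing no $b_i$. Thus $x(\cD^N)=p^{-N}\mathbb Z\cap[0,1)$.

\begin{proof}[Proof of Theorem \ref{thm:intersect}]
We may assume that the $A_i$ are non-empty. After reflecting some of them, we may also assume that the $g_i$ are increasing. Write $g_i(x)=b_i^{q_i}(z_i+t_ix)$ with $q_i\in\mathbb Z$ and $t\in\cT$. Let $\cM_i$ be the face of invariant measures on $A_i$. The topological entropy of $A_i$ is $\dim A_i\cdot\log b_i$ by \cite{Fur67}, so $\Delta(\nu)\ge1-\dim A_i$ for $\nu\in\cM_i$.

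By compactness, $d(\cE_{b_i,n}(y),\cM_i)\to0$ uniformly for $y\in A_i$. So by \eqref{eq:stable}, for any $\epsilon>0$ and large $N$, every point of the set in question lies within $p^{-N}$ of $x(a)$ for a word $a$ counted by $Z_N(t,z,\epsilon)$. Now apply Theorem \ref{thm:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integers}]
Choose $N$ with $p^N\le X<p^{N+1}$. Put $q_i=\lceil\log_{b_i}X\rceil=N_i+O(1)$ and $t_i=z_i=Xb_i^{-q_i}$. For $n\in[X,2X)$, let
\[
\cE^i(n)=\cE_{b_i,q_i}(nb_i^{-q_i})=\frac1{q_i}\sum_{j=1}^{q_i}\delta_{n/b_i^j\bmod1}.
\]
The first base-$b_i$ digits of the points $n/b_i^j\bmod1$ are the digits of $n$, with at most one omitted or added.

The map $a\mapsto X+\lfloor Xx(a)\rfloor$ is injective on $\cD^N$, and every $n\in[X,2X)$ is within $p$ of its image. If $n$ is within $p$ of the image of $a$, then \eqref{eq:stable} gives
\[
d\big(\cE^i(n),\cE_{b_i,N_i}(z_i+t_ix(a))\big)=O(1/N).
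\]
So Theorems \ref{thm:upper} and \ref{thm:lower} apply, with $X$ in place of $\lambda^{-N}$, to the number of $n\in[X,2X)$ such that $\cE^i(n)$ is close to $\cM_i$ for all $i$.

For (1), let $\nu_i$ be the law of a number whose digits are independent and uniform in $D_i$. It is non-atomic, so it gives no mass to the closure of the set of points whose first digit is outside $D_i$. If $\cE^i(n)$ is close enough to $\nu_i$, then at most $\epsilon\log X$ digits of $n$ lie outside $D_i$. Theorem \ref{thm:lower} gives the bound.

For (2), let $\cM_i$ be the face of invariant measures on the set of points with all digits in $D_i$. Let $n$ be counted by $\mathcal N_\epsilon(X)$. Correcting its exceptional digits one at a time and using \eqref{eq:stable}, we find that $d(\cE^i(n),\cM_i)\le O(\epsilon)+o(1)$. Theorem \ref{thm:upper} gives the bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graham}]
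Take the bases $3,5,7$ and $D_i=\{0,\dots,(b_i-1)/2\}$. Then
\[
\delta=\frac{\log2}{\log3}+\frac{\log3}{\log5}+\frac{\log4}{\log7}-2=0.02595\ldots
\]
By Legendre's formula, the exponent of the prime $b_i$ in $\binom{2n}n$ is the number of $j\ge1$ for which the fractional part of $n/b_i^j$ is at least $1/2$. The measure $\nu_i$ of the previous proof is non-atomic and is supported on $[0,1/2]$, so it gives no mass to the closed arc $[1/2,1]$. Hence, if $\cE^i(n)$ is close enough to $\nu_i$ and $X$ is large, then $b_i$ contributes at most $n^{\epsilon/3}$ to $\binom{2n}n$. The previous proof supplies at least $X^{0.0259}$ integers $n\in[X,2X)$ for which this holds for all three primes.

If $b_i$ does not divide $\binom{2n}n$, then all base-$b_i$ digits of $n$ lie in $D_i$. So the second assertion follows from Theorem \ref{thm:integers}(2), summed over dyadic ranges.
\end{proof}

\end{document}
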